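\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\Gamma}
\newcommand{\bd}{\partial}
\newcommand{\K}{\mathrm K}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\B}{\mathcal B}
\newcommand{\Comp}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\Cr}{C^*_r\G}
\newcommand{\hi}{C(\bd\G)\rtimes\G}
\newcommand{\Cdim}{\operatorname{Confdim}\bd\G}
\newcommand{\e}{\epsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}

\begin{document}
\title{Conformal dimension and the K-homology of hyperbolic groups}
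\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the boundary crossed product and the reduced C*-algebra of every non-elementary hyperbolic group have uniformly $p$-summable K-homology as soon as $p$ exceeds the conformal dimension of the boundary. For the reduced C*-algebra, summability over the group algebra fails for all smaller $p\geq1$. The main step is to prove that the $\gamma$-element acts as the identity on the K-homology of the reduced C*-algebra. It rests on a family of uniformly bounded representations, which also yields Shalom's conjecture on proper affine actions.
\end{abstract}
\maketitle

\section*{Introduction}
A Fredholm module over a C*-algebra $A$ is \emph{$p$-summable} over a dense subalgebra $\mathcal A$ if its defining relations hold on $\mathcal A$ modulo the Schatten ideal $\LL^p$. Following Emerson and Nica \cite{EN}, the K-homology of $A$ is \emph{uniformly $p$-summable} over $\mathcal A$ if every class has such a representative. The admissible values of $p$ measure a kind of dimension: for the smooth functions on a closed manifold, any $p$ above the dimension will do.

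Let $\G$ be a hyperbolic group, always assumed non-elementary. Emerson and Nica proved that $\hi$ has uniformly $p$-summable K-homology when $p$ exceeds both $2$ and the visual dimension of the boundary. They assumed that $\G$ is torsion-free and \emph{regular}, meaning that $\bd\G$ has a self-map without fixed points. For $\Cr$ their method only sees the summand cut out by the $\gamma$-element, and they obtained uniform summability for certain a-T-menable groups. They left three questions. Does the reduced $\gamma$-element have a finitely summable representative? Does $\gamma$ act as the identity on $\K^*(\Cr)$? Is $\K^*(\Cr)$ uniformly summable over $\C\G$? Cabrera and Puschnigg \cite{CP} answered the first, with a degree depending on the number of generators and on the hyperbolicity constant.

We remove the hypotheses, answer the other two questions, and identify the degree. It is the Ahlfors regular conformal dimension $\Cdim$, a quasi-isometry invariant which is at most the visual dimension.

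\begin{thma}
For every hyperbolic group $\G$, the K-homology of $\hi$ is uniformly $p$-summable for every $p>\Cdim$.
\end{thma}

\begin{thmb}
For every hyperbolic group $\G$, the K-homology of $\Cr$ is uniformly $p$-summable over $\C\G$ for every $p>\Cdim$, and for no $p$ with $1\leq p<\Cdim$.
\end{thmb}

The threshold is $0$ for virtually free groups. For uniform lattices in $\mathrm{SO}(n,1)$, $\mathrm{SU}(n,1)$ and $\mathrm{Sp}(n,1)$ it is $n-1$, $2n$ and $4n+2$. Theorem B covers groups with property (T) because of the following result.

\begin{thmc}
For every hyperbolic group $\G$, the $\gamma$-element acts as the identity on $\K^*(\Cr)$.
\end{thmc}

For torsion-free $\G$ this identifies $\K^*(\Cr)$ with $\K^*(B\G)$, by the description of the $\gamma$-part recalled in \cite{EN}. Theorem C is not a formal consequence of the Baum--Connes conjecture: Skandalis \cite{Sk} showed that $\gamma$ need not descend to the identity of $\KK(\Cr,\Cr)$. The representations built for its proof also settle a conjecture of Shalom.

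\begin{thmd}
Every hyperbolic group has a proper affine action on a Hilbert space whose linear part is uniformly bounded. The cocycle grows at least like the square root of the word length.
\end{thmd}

\smallskip\noindent\textbf{Other results.}
Puschnigg \cite{Pu} showed that the reduced C*-algebra of a higher rank lattice has no non-zero class which is finitely summable over the group algebra. Summability for other purely infinite algebras is studied in \cite{GM,Ger}, and the unbounded version of the problem in \cite{DGL}. Nishikawa \cite{Nis} proved Shalom's conjecture for $\mathrm{Sp}(n,1)$. Gartland and Zheng \cite{GZ} recently obtained proper uniformly Lipschitz actions of hyperbolic groups on $\ell^p$, for $p$ below the conjugate exponent of the conformal dimension.

Our K-cycles are variants of the twisted cycles of \cite{EN}, and our duality argument reworks Emerson's shift along geodesic rays \cite{Em}. The deformation in Section \ref{sec:ub} is modelled on the one for trees \cite{JV,PS}. Using uniformly bounded representations to study $\gamma$ is an idea of Julg \cite{Ju}, and conjugation by exponential weights is central to Lafforgue's work \cite{Laf}, whose main theorem we use. The metric of Section \ref{sec:metric} is a substitute for that of Mineyev and Yu \cite{MY}. Its construction relies on coalescence of random geodesics, studied in hyperbolic groups by Basu and Mj \cite{BM}.

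\section{Outline}
For $Q>0$, let $\LL^{Q+}$ be the ideal of compact operators with singular values $O(n^{-1/Q})$. It is contained in $\LL^p$ for $p>Q$. The positive assertions in Theorems A and B follow from a more precise statement.

\begin{thm}[Uniform summability]\label{main}
Let $d_Q$ be an Ahlfors $Q$-regular metric on $\bd\G$, quasisymmetric to a visual metric. There is a $\G$-invariant $*$-subalgebra $\mathcal A\subseteq C(\bd\G)$, containing the $d_Q$-Lipschitz functions, such that the K-homology of $\hi$ is uniformly $Q^+$-summable over $\mathcal A\rtimes_{\rm alg}\G$. The K-homology of $\Cr$ is uniformly $Q^+$-summable over $\C\G$.
\end{thm}

The negative assertion comes from a single class.

\begin{thm}[Lower bound]\label{lower}
If an even Fredholm module over $\Cr$ has non-zero index and is $p$-summable over $\C\G$, where $p\geq1$, then $p\geq\Cdim$.
\end{thm}

Section \ref{sec:local} constructs summable cycles. Section \ref{sec:dual} shows that they exhaust $\K^*(\hi)$ and $\gamma\K^*(\Cr)$.

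The next three sections prove Theorem C. A cycle whose operator is a limit of finite propagation operators is fixed by $\gamma$, by Lafforgue's theorem. So the task is to deform an arbitrary cycle into one of this kind. Uniformly bounded representations can be used for this, because they become unitary after tensoring with the regular representation. We obtain them by measuring how far a function on $\G$ is from being locally polynomial, as in the classical description of Besov spaces. Polynomials make sense because $\G$ has an invariant metric whose Busemann functions span, locally, a finite-dimensional space.

Section \ref{sec:lower} proves Theorem \ref{lower} by means of combinatorial modulus and a variant of Haagerup's inequality.

\smallskip\noindent\textbf{Further problems.}
We do not decide $p$-summability at $p=\Cdim$, nor for $p<1$ when $\Cdim=1$. We also do not determine the best degree for $\hi$ in general. If $\G$ is torsion-free and $\chi(\G)=0$, a class of index one extends to $\hi$ by the Gysin sequence of \cite{EN}. In that case Theorem \ref{lower} shows that Theorem A is sharp, for $p\geq1$, over subalgebras containing $\C\G$.

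\section{Preliminaries}
\subsection{Geometry}
Fix a finite symmetric generating set $S$, with word metric $d$, length $|g|$ and Gromov product $(x|y)_z$. Choose an integer $\delta$ such that
\[(x|y)_z\geq\min\{(x|w)_z,(w|y)_z\}-\delta .\]
We write $[x,y]$ for a geodesic, so that $d(z,[x,y])=(x|y)_z+O(1)$. Let $d_\e$ be a metric on $\overline\G=\G\cup\bd\G$ with $d_\e(x,y)\asymp e^{-\e(x|y)_1}$ for $x\neq y$. By definition, $\Cdim$ is the infimum of the $Q$ for which there is a metric $d_Q$ as in Theorem \ref{main}. The letter $C$ denotes constants which depend only on choices already made, and which may change from line to line.

\subsection{K-cycles}
Representations are unital, and $\equiv$ means equality modulo compact operators. Given a representation on a Hilbert space or module, consider its commutant modulo compacts. An invertible element of this commutant is an even cycle, and an involution is an odd cycle. More generally, a homomorphism from a C*-algebra $D$ into the commutant gives a \emph{Paschke map} from $\K_*(D)$ to the relevant group $\KK_{*+1}$. These maps commute with suspension up to sign. By Paschke duality \cite[Chs.~5 and 8]{HR}, every class in $\K^*(\Cr)$ is represented on an infinite multiple of the regular representation $\lambda$ by an essential unitary, self-adjoint in the odd case.

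\subsection{The $\gamma$-element}
Put $R_*(\G)=\KK^\G_*(\C,\C)=\K^*(C^*\G)$, and let $\gamma\in R_0(\G)$ be the $\gamma$-element \cite{KS}. We write $\rtimes$ and $\rtimes_r$ for full and reduced crossed products. We use the following facts.
\begin{enumerate}[label=(K\arabic*),leftmargin=30pt]
\item $\gamma$ acts as the identity on $\K_*(B\rtimes_r\G)$ for every $\G$-C*-algebra $B$ \cite{Laf}.
\item A morphism in $\KK^\G$ which is invertible over every finite subgroup is invertible on $\gamma$-parts \cite{MN}. By (K1), it induces an isomorphism on the K-theory of reduced crossed products.
\item The action on $\bd\G$ is amenable \cite{Ada}. Hence $\G$ is exact, $\K^*(\hi)=\KK^\G_*(C(\bd\G),\C)$, and $\gamma\otimes1_{C(\bd\G)}=1_{C(\bd\G)}$ \cite{Tu}.
\item Homotopy invariant, stable, split exact functors on separable $\G$-C*-algebras factor uniquely through $\KK^\G$. Natural transformations between them are natural for $\KK^\G$-morphisms \cite{Th,Mey}.
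\end{enumerate}
Let $\Delta\colon\Cr\to\Cr\otimes C^*\G$ send $g$ to $g\otimes g$. The action of $a\in R_*(\G)$ on $x\in\K^*(\Cr)$, given by reduced descent, is $a\cdot x=\Delta^*(x\otimes a)$. Write $\bar x$ for the image of $x$ in $R_*(\G)$. Since the coproduct of $\Cr$ is cocommutative,
\begin{equation}\label{comm}
\bar x\cdot x'=\pm\,\bar{x}'\cdot x\qquad(x,x'\in\K^*(\Cr)).
\end{equation}

\section{Local K-cycles and their summability}\label{sec:local}
\subsection{Cycles over the reduced C*-algebra}
Let $H_1$ be a separable infinite-dimensional Hilbert space. An operator on $\ell^2(\G,H_1)$ has \emph{propagation at most $l$} if its $(g,h)$ entry vanishes for $d(g,h)>l$. It is \emph{band-dominated} if it is a norm limit of finite propagation operators. A cycle for $\Cr$ on $(\lambda,\ell^2(\G,H_1))$ is \emph{local} if its operator is band-dominated.

Put $\mathfrak B_0=C_0(\G,\Comp(H_1))$. Let $\mathfrak B$ consist of the bounded $f\colon\G\to\B(H_1)$ such that $g\mapsto f(gs)-f(g)$ lies in $\mathfrak B_0$ for all $s\in S$. The group acts by left translation on
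\[E=\mathfrak B/\mathfrak B_0\qquad\text{and on}\qquad E'=C(\bd\G)\otimes\Comp(H_1)+\B(H_1)\subseteq E .\]
The algebra $E$ is a variant of the stable Higson corona \cite{EM}.

Let $B$ be a unital separable $\G$-C*-algebra. Give $\ell^2(\G,H_1)\otimes B$ the diagonal action of $\G$, and define a regular representation $r$ of $(\mathfrak B\otimes_{\max}B)\rtimes_r\G$ on it by
\[r(f\otimes b)\zeta(g)=\big(f(g^{-1})\otimes g(b)\big)\zeta(g),\qquad r(h)\zeta(g)=\zeta(gh).\]
It sends $\mathfrak B_0\otimes B$ to compact operators, and it commutes with the diagonal action modulo compacts. After descent, the diagonal action is a representation of $\Cr$, by Fell absorption. Since $\G$ is exact, we get Paschke maps
\[\Phi_B\colon\K_*\big((E\otimes_{\max}B)\rtimes_r\G\big)\to\KK_{*+1}(\Cr,B\rtimes\G).\]
They are natural for unital homomorphisms, so they extend by unitization to a natural transformation on all separable $B$. The same holds for any invariant subalgebra of $E$. Let
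\[\Phi\colon\K_*(E\rtimes_r\G)\to\K^{*+1}(\Cr)\]
be the Paschke map of $r$ on $\ell^2(\G,H_1)$. It is $\Phi_\C$ followed by the trivial representation, and $\Phi_\C(y)=\Delta^*(\Phi(y)\otimes1_{C^*\G})$. Thus (K4) gives
\begin{equation}\label{linear}
\Phi(a\cdot y)=\pm\,a\cdot\Phi(y)\qquad(a\in R_*(\G)),
\end{equation}
with no sign when $a$ is even.

\begin{prop}\label{localgamma}
If $x\in\K^*(\Cr)$ is represented by a local cycle, then $\gamma\cdot x=x$.
\end{prop}
\begin{proof}
Let $T$ be the operator. By Ozawa's theorem \cite{Oz}, there are finitely supported $\varphi_n\to1$ on $\G$ such that the Schur multipliers $\varphi_n(g^{-1}h)$ are uniformly completely bounded. Applied to $T$, they give finite propagation operators converging to $T$ in norm. These still commute with $\lambda$ modulo compacts, so they lie in $r(\mathfrak B\rtimes_{\rm alg}\G)$. Hence $T\in r(\mathfrak B\rtimes_r\G)$. The quotient of this algebra by the compacts is $E\rtimes_r\G$. So $x$ is in the range of $\Phi$, and (K1) and \eqref{linear} apply.
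\end{proof}

\subsection{Cycles over the crossed product}
Fix $d_Q$ as in Theorem \ref{main}. The \emph{shadows} are the sets $O_R(g)=\{\xi\in\bd\G:(1|\xi)_g\leq R\}$. Choose $\xi(g)\in O_{R_0}(g)$ for a fixed large $R_0$. Each $\phi\in C(\bd\G)$ extends continuously to $\overline\G$ by $\tilde\phi(g)=\phi(\xi(g))$. We also view $\tilde\phi$ as a multiplication operator on $\ell^2\G$.

Let $\mathcal A$ consist of the $\phi$ such that, for every $R$, the function $g\mapsto\operatorname{osc}(\phi,O_R(g))$ lies in weak $\ell^Q$. This is a $\G$-invariant $*$-algebra. If $\phi\in\mathcal A$, then $g\mapsto\tilde\phi(gs)-\tilde\phi(g)$ lies in weak $\ell^Q$ for all $s$. The next lemma is a form of a familiar estimate in $\ell^p$-cohomology, see \cite{BK}.

\begin{lem}
The algebra $\mathcal A$ contains the $d_Q$-Lipschitz functions.
\end{lem}
\begin{proof}
The shadow $O_R(g)$ lies in a $d_\e$-ball $B_g\subseteq\bd\G$ of radius $Ce^{-\e|g|}$ centred at $\xi(g)$. Let $D_g$ be the $d_Q$-diameter of $B_g$. The boundary is uniformly perfect, so the two metrics are power quasisymmetric \cite[Ch.~11]{Hei}. Therefore $B_g$ contains a $d_Q$-ball of radius $D_g/C$, and for some $\alpha>0$ we have $D_h\leq Ce^{-\alpha(|h|-|g|)}D_g$ whenever $B_h$ meets $B_g$ and $|h|\geq|g|$.

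A point lies in boundedly many $B_g$ with a given $|g|$. Hence it lies in boundedly many $B_g$ with $D_g\in[t,2t]$. Integrating against the $Q$-regular measure, there are at most $Ct^{-Q}$ such $g$.
\end{proof}

Fix distinct points $\xi_1,\xi_2\in\bd\G$. Represent $\hi$ on $\ell^2\G\oplus\ell^2\G$ by $\lambda\oplus\lambda$ and
\[\pi(\phi)(\delta_g,\delta_h)=\big(\phi(g\xi_1)\delta_g,\ \phi(h\xi_2)\delta_h\big).\]
Choose a real $d_Q$-Lipschitz function $\phi_0$ such that $v_1=\cos\tilde\phi_0$ vanishes near $\xi_1$ and $v_2=\sin\tilde\phi_0$ vanishes near $\xi_2$. Define an isometry by
\[V\delta_g=\big(v_1(g^{-1})\delta_g,\ v_2(g^{-1})\delta_g\big).\]
If $v_i(g^{-1})\neq0$, then $(g^{-1}|\xi_i)_1$ is bounded, so $g\xi_i\in O_R(g)$ for a fixed $R$. Consequently
\begin{equation}\label{V}
\pi(\phi)V-V\tilde\phi\in\LL^{Q+},\qquad \pi(g)V-V\lambda(g)\in\LL^{Q+}\qquad(\phi\in\mathcal A,\ g\in\G).
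\end{equation}
Now use the formula for $r$ with $H_1=\C$ and with $C(\overline\G)$ in place of $\mathfrak B$. The operators $r(y)$ commute with $\tilde\phi$ modulo compacts. So $y\mapsto Vr(y)V^*$ defines Paschke maps, natural in $B$,
\[\Psi_B\colon\K_*\big((C(\bd\G)\otimes B)\rtimes\G\big)\to\KK^\G_{*+1}(C(\bd\G),B).\]

\begin{prop}\label{summable}
Every class in the range of $\Psi_\C$ is $Q^+$-summable over $\mathcal A\rtimes_{\rm alg}\G$. Every class in $\Phi(\K_*(E'\rtimes_r\G))$ is $Q^+$-summable over $\C\G$.
\end{prop}
\begin{proof}
Approximate a projection or unitary over $\hi$ by a matrix over $\mathcal A\rtimes_{\rm alg}\G$, self-adjoint in the first case. Replace its coefficients $\phi$ by $\tilde\phi$, and call the result $y$. The commutators of $r(y)$ with $\lambda(g)$ and with $\tilde\phi$, for $\phi\in\mathcal A$, lie in $\LL^{Q+}$. Put $T=Vr(y)V^*$, adding $1-VV^*$ in the unitary case. By \eqref{V}, $T$ commutes with $\pi(\mathcal A\rtimes_{\rm alg}\G)$ modulo $\LL^{Q+}$.

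For $E'$, take $T=r(y)$, where the coefficients of $y$ are sums of constants in $\B(H_1)$ and of functions $\tilde\phi\otimes k$, with $\phi\in\mathcal A$ and $k$ of finite rank. Then $T$ commutes with $\C\G$ modulo $\LL^{Q+}$.

In both settings, the class is represented by a spectral projection of $T$ across a gap near $1/2$, or by the polar part of the Fredholm operator $T$. These have the form $f(T)$ or $Tf(T^*T)$, with $f$ holomorphic near the spectrum. They satisfy the projection or unitary relations up to finite rank. Their commutators lie in $\LL^{Q+}$ by the Cauchy formula and the identity
\[[(z-T)^{-1},a]=(z-T)^{-1}[T,a](z-T)^{-1}.\]
This remains valid when $\LL^{Q+}$ is only quasi-normed: on a short arc, the integrand is a geometrically convergent power series in $\LL^{Q+}$, which can be integrated term by term.
\end{proof}

\section{Poincar\'e duality}\label{sec:dual}
We prove the surjective half of Emerson's duality \cite{Em}, for all hyperbolic groups. Let $e_0,e_1$ be projections in $M_n(\Cr)$. Let $u\in M_n(\hi)$ satisfy $u^*u=e_0$ and $uu^*=e_1$, and let $\tilde u$ be a lift to $M_n(C(\overline\G)\rtimes\G)$. The compression
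\begin{equation}\label{triple}
r(e_1)r(\tilde u)\colon\ r(e_0)(\ell^2\G)^n\to r(e_1)(\ell^2\G)^n
\end{equation}
is an even Fredholm module for $\Cr$, acting by $\lambda$.

\begin{lem}\label{indexone}
There is a triple $(e_0,e_1,u)$ whose class $w\in\K^0(\Cr)$ has $F$-equivariant index $1$ for every finite subgroup $F$. In particular, $v\bar w=\gamma$ for some $v\in R_0(\G)$.
\end{lem}
\begin{proof}
Let $X$ be a Rips complex which is a universal proper $\G$-space \cite{MS}. Its compactification $\overline X=X\cup\bd\G$ is $F$-contractible for each finite $F$ \cite{RS}. By (K2), the map $\Cr\to C(\overline X)\rtimes_r\G$ is an isomorphism on K-theory. Hence the relative groups satisfy
\[\K_0(\Cr\to\hi)\cong\K_0(C(\overline X)\rtimes_r\G\to\hi)\cong\K_0(C_0(X)\rtimes\G).\]
Elements of the first group are represented by triples. Choose one corresponding to the projection $\sum_g c\,g(c)\,g$, where $c\in C_c(X)$ is a cut-off function, so that $\sum_g g(c)^2=1$.

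Let $x_0\in X$ be fixed by $F$. Represent $C(\overline X)\rtimes_r\G$ on $\ell^2\G$ by right translations and by multiplication with $g\mapsto f(g^{-1}x_0)$. This representation commutes with $\lambda(F)$. It agrees with $r$ on $\Cr$, and it induces the same map from $\hi$ to the Calkin algebra. So the $F$-index is defined compatibly on all three groups. The chosen projection acts as the rank one projection onto the $F$-invariant vector $g\mapsto c(g^{-1}x_0)$, so its index is $1$. The last assertion follows from (K2).
\end{proof}

\begin{thm}\label{gammapart}
We have $\gamma\K^{*+1}(\Cr)\subseteq\Phi(\K_*(E'\rtimes_r\G))$.
\end{thm}
\begin{proof}
Let $\sigma$ be a unilateral shift on $H_1$, and put $T_i=e_i\otimes\sigma+(1-e_i)\otimes1$. Then
\[y=T_1T_0^*+u\otimes(1-\sigma\sigma^*)\]
is a unitary over $E'\rtimes_r\G$. The operator $r(T_1T_0^*)$ is an invariant partial isometry, so $\Phi([y])=w$. If $x=\gamma\cdot x$, put $x'=v\cdot x$. By \eqref{comm} and \eqref{linear},
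\[x=\bar w\cdot x'=\pm\,\bar x'\cdot w=\pm\,\Phi(\bar x'\cdot[y]).\qedhere\]
\end{proof}

\begin{thm}\label{duality}
The map $\Psi_\C\colon\K_*(\hi)\to\K^{*+1}(\hi)$ is surjective.
\end{thm}
\begin{proof}
Take $B=C(\bd\G)$. Let $\iota_1,\iota_2$ be the two embeddings of $\hi$ in $C(\bd\G\times\bd\G)\rtimes\G$, and consider the unitary
\[\theta=\iota_2(u)^*\iota_1(u)+1-e_0 .\]
We claim that $\Psi_B([\theta])=\bar w\otimes1_B$.

The restriction of $\theta$ to the diagonal is $1$. So $\theta-1$ lifts to a matrix $y$ over $J\rtimes\G$, where $J\subseteq C(\overline\G\times\bd\G)$ is the ideal of functions vanishing on the diagonal of $\bd\G\times\bd\G$. Put $T=r(y)$. Then $\Psi_B([\theta])$ is the class of $(\pi,1+VTV^*)$.

Let $\pi'$ be the action of $C(\bd\G)$ on $\ell^2\G\otimes B$ through the second factor. If $f\in J$ is supported away from the diagonal and $f(g^{-1},g^{-1}\xi)\neq0$, then $\xi\in O_R(g)$ for a fixed $R$. On such pairs, $\tilde\phi(g)-\phi(\xi)\to0$ uniformly as $g\to\infty$. Hence $\tilde\phi-\pi'(\phi)$ becomes compact when multiplied by $T$ on either side. Put $V_t=(\cos t,\ \sin t\;V)$ for $0\leq t\leq\pi/2$. By \eqref{V}, the pairs $(\pi'\oplus\pi,\,1+V_tTV_t^*)$ form an operator homotopy. Thus $\Psi_B([\theta])$ is the class of $(\pi',1+T)$.

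The partial isometry $r(\iota_2(u))$ commutes exactly with $\G$ and with $\pi'$. Composing with it turns $(\pi',1+T)$ into the cycle \eqref{triple} tensored with $B$, plus a degenerate cycle. This proves the claim.

By Lemma \ref{indexone} and (K3), $t=\bar w\otimes1_B$ is invertible in $\KK^\G(B,B)$. Given $x\in\KK^\G_*(B,\C)$, put $x'=t^{-1}\otimes_Bx$. By (K4),
\[\Psi_\C(x'_*[\theta])=\pm\,t\otimes_Bx'=\pm\,x.\qedhere\]
\end{proof}

Together with Proposition \ref{summable}, this proves Theorem \ref{main} for $\hi$, and hence Theorem A.

\section{A metric of finite rank}\label{sec:metric}
Give the edges of the Cayley graph independent random lengths, equal to $1$ or $2$ with probability $1/2$. For a configuration $\omega$, let $d_\omega$ be the resulting path metric. Put
\[\rho(x,y)=\mathbb E\,d_\omega(x,y),\qquad\rho_y=\rho(y,\cdot).\]
Then $\rho$ is a left-invariant metric and $d\leq\rho\leq2d$. Every $\omega$-geodesic is a $(2,0)$-quasi-geodesic for $d$. By the Morse lemma, it stays at bounded Hausdorff distance from any word geodesic with the same endpoints, uniformly in $\omega$.

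\begin{lem}\label{metric}
The metric $\rho$ has the following properties.
\begin{enumerate}[label=(\alph*),leftmargin=22pt]
\item $2(y|b)_x-C\leq\rho(y,x)+\rho(x,b)-\rho(y,b)\leq4(y|b)_x+C$.
\item There is $\kappa>0$ such that, whenever $d(b,b')=1$,
\[|(\rho_y-\rho_{y'})(b)-(\rho_y-\rho_{y'})(b')|\leq Ce^{-\kappa(y|y')_b}.\]
\item For every $K$ there is a finite-dimensional space $W$ of functions on $\G$ such that, for every $y$, the function $\rho_y-\rho_1$ agrees on $\{b:(y|b)_1\leq K\}$ with an element of $W$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) A centre $z$ of the triangle $x,y,b$ is close to the three $\omega$-geodesic sides. So the expression for $d_\omega$ equals $2d_\omega(x,z)+O(1)$, and $d(x,z)=(y|b)_x+O(1)$.

(b) Let $n=(y|y')_b$, and let $\sigma$ be a word geodesic from $b$ to $y$. There is $M$ such that every $\omega$-geodesic from $\{b,b'\}$ to $\{y,y'\}$ passes within $M$ of $\sigma(t)$ for all $t\leq n$. There is $M'$ such that an $\omega$-geodesic between points $M$-close to $\sigma(t)$ and $\sigma(t')$ stays within $M'$ of $\sigma[t,t']$. Fix an integer $l>8M+M'$. Call $t\in[2l,n-2l]$ a \emph{bottleneck} if, in the ball of radius $2l+M'+1$ about $\sigma(t)$, the edges of $\sigma$ have length $1$ and all other edges have length $2$.

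Suppose that $t$ is a bottleneck. Take one of our four $\omega$-geodesics, and consider its portion between points near $\sigma(t-2l)$ and $\sigma(t-l)$. If it avoided $\sigma$, its length would be at least $2(l-2M)$. But its endpoints are joined by a path of length at most $l+4M$. So it meets $\sigma$, necessarily before $\sigma(t)$. In the same way the geodesic meets $\sigma$ after $\sigma(t)$. Between these two points, $\sigma$ is itself an $\omega$-geodesic. Thus all four distances split at $\sigma(t)$, and their alternating sum vanishes.

The alternating sum is always at most $4$ in absolute value. There are $n/C-O(1)$ disjoint balls of the above kind. They give bottlenecks independently, each with probability bounded below. This proves (b).

(c) There is a ball $B$ about $1$ which meets every $\omega$-geodesic from $y$ to $b$ whenever $(y|b)_1\leq K$. The vector
\[t_\omega(y)=\big(d_\omega(y,z)-d_\omega(y,1)\big)_{z\in B}\]
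ranges over a finite set, and
\[d_\omega(y,b)-d_\omega(y,1)-d_\omega(1,b)=\min_{z\in B}\big(t_\omega(y)_z+t_\omega(b)_z\big).\]
By the Morse lemma, $t_\omega(y)$ depends only on the edges in a fixed neighbourhood of $[1,y]$. When $(y|b)_1\leq K$, the neighbourhoods of $[1,y]$ and $[1,b]$ meet only inside a fixed ball $B'$. So $t_\omega(y)$ and $t_\omega(b)$ are independent, conditionally on $\omega|_{B'}$. Taking expectations, we may let $W$ be the span of the constants and of the finitely many functions $b\mapsto\mathbb P\big(t_\omega(b)=t\ \big|\ \omega|_{B'}=\omega'\big)$.
\end{proof}

\section{Uniformly bounded representations}\label{sec:ub}
\subsection{Partitions of unity}
By Lemma \ref{metric}(a), we can choose $K_0$ and a smooth $\theta\colon\mathbb R\to[0,1]$ such that $\theta(\rho(y,x)+\rho(x,b)-\rho(y,b))$ equals $1$ when $(y|b)_x=0$, and vanishes when $(y|b)_x>K_0$. Put $K=K_0+\delta$ and fix an integer $j>K$. Let $x^-\in[1,x]$ be at distance $\min\{j,|x|\}$ from $x$, and put
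\[\theta_x=\theta\big(\rho(x^-,x)+\rho_x-\rho_{x^-}\big).\]
Then $\theta_x(b)=1$ if $x$ lies on a geodesic from $1$ to $b$. By hyperbolicity, $\theta_x$ is supported in $\{b:(1|b)_x\leq K\}$. Define
\[\chi_x(b)=\theta_x(b)\Big/\sum_{|x'|=|x|}\theta_{x'}(b)\quad\text{if }|b|\geq|x|,\qquad\chi_x(b)=0\quad\text{otherwise}.\]
The $\chi_x$ with $|x|=n$ sum to $1$ on $\{|b|\geq n\}$. If $\theta_x\theta_y\neq0$ and $||x|-|y||\leq1$, then $d(x,y)\leq2K+2\delta+1$. If $\theta_x(b)\neq0$ and $|b|\leq|x|$, then $d(x,b)\leq2K$.

\subsection{Polynomials}
Put $U_K(y)=\{b\in\G:(y|b)_1\leq K\}$. If $(y|y')_1>K+2\delta$, then $U_K(y)\subseteq U_{K+\delta}(y')\subseteq U_{K+2\delta}(y)$. By compactness of $\overline\G$, there are finitely many continuous functions $w_i\colon\overline\G\to[0,1]$ and sets $U_i\subseteq\G$ such that:
\begin{itemize}[leftmargin=20pt]
\item each $y\in\G$ has $w_i(y)=1$ for some $i$;
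\item $U_K(y)\subseteq U_i\subseteq U_{K+2\delta}(y)$ whenever $y\in\G$ and $w_i(y)\neq0$;
\item $w_0=\delta_1$ and $U_0=\G$, while $w_i(1)=0$ for $i\neq0$.
\end{itemize}
Say that $y$ is \emph{behind} $(x,i)$ if $(y|b)_x\leq K+3\delta$ for all $b\in xU_i$. By hyperbolicity,
\begin{equation}\label{behind}
\text{if $w_i(x^{-1}o)\neq0$ and $(y|o)_x>K+3\delta$, then $o$ and $y$ are behind $(x,i)$.}
\end{equation}
By Lemma \ref{metric}(c), the functions $(\rho_y-\rho_1)|_{U_i}$ with $y$ behind $(1,i)$ span a finite-dimensional space. Choose $R_1$ so that, for every $i$, those with $|y|\leq R_1$ already span it.

Choose $\beta$ such that balls of radius $n$ have at most $Ce^{\beta n}$ elements, and an integer $m$ with $\kappa m\geq\beta+1$. Let $\PP_x$ be the space of polynomials of degree at most $m$ in the functions $\rho_y-\rho_x$, $d(x,y)\leq R_1$. It is finite-dimensional, and it has the following property.
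\begin{enumerate}[label=(P),leftmargin=26pt]
\item A polynomial of degree at most $m$ in differences $\rho_y-\rho_{y'}$, with all $y,y'$ behind $(x,i)$, agrees on $xU_i$ with an element of $\PP_x$.
\end{enumerate}
Put $F_i=U_i\cap B(1,R)$, where $R\geq2K$ is chosen so large that the following holds. If $d(x,y)\leq2K+2\delta+1$, then an element of $\PP_x+\PP_y$ which vanishes on $xF_i\cap yF_{i'}$ vanishes on $xU_i\cap yU_{i'}$. Such an $R$ exists, since there are finitely many configurations up to translation and the spaces are finite-dimensional.

Let $q_i$ be the orthogonal projection in $\ell^2(F_i)$ with kernel $\PP_1|_{F_i}$ for $i\neq0$, and with kernel the constants for $i=0$. Put $Y=\bigoplus_i\ell^2(F_i)$. For a basepoint $o\in\G$ and a function $f$ on $\G$, define $D_of\colon\G\to Y$ by
\[(D_of)(x)_i=w_i(x^{-1}o)\;q_i\big(b\mapsto f(xb)\big).\]
Let $\ell_o(f)$ be the mean of $f$ over $B(o,R)$.

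\subsection{Atoms}
An \emph{atom at $x$, relative to $o$}, is a function $\varphi$ on $\G$ with the following properties, for a fixed constant $C$. It is bounded by $C$ and supported in $\{b:(o|b)_x\leq K\}$. Outside $B(x,C)$ it equals $G\big((\rho_y-\rho_x)_{y\in B(x,C)}\big)$, where $G$ has derivatives of order at most $m+1$ bounded by $C$.

\begin{lem}\label{synthesis}
There is an equivariant family of row-finite matrices $\Sigma_o$, taking $Y$-valued functions to scalar functions, such that
\[f=\ell_o(f)+\Sigma_oD_of\]
for every $f$, and $\Sigma_o(\delta_x\otimes v)$ is an atom at $x$, relative to $o$, for every unit vector $v\in Y$.
\end{lem}
\begin{proof}
It suffices to treat $o=1$ and then translate. Choose $i(x)$ with $w_{i(x)}(x^{-1})=1$. Then $\chi_x$ is supported in $xU_{i(x)}$. For $\zeta\colon\G\to Y$, regard $\zeta(x)_{i(x)}$ as a function $\zeta_x$ on $xF_{i(x)}$.

Let $|y|=|x|+1$ and $\chi_x\chi_y\neq0$. By the choice of $R$, there is a linear map $\Lambda_{xy}$ into $\PP_x+\PP_y$ which recovers any element of $\PP_x+\PP_y$ on $xU_{i(x)}\cap yU_{i(y)}$ from its values on $xF_{i(x)}\cap yF_{i(y)}$. Up to translation, we take these maps from a finite list. Put
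\[\Sigma_1\zeta=\sum_x\one_{\{|b|=|x|\}}\,\chi_x\,\zeta_x+\sum_{|y|=|x|+1}\chi_x\chi_y\,\Lambda_{xy}(\zeta_x-\zeta_y).\]
The sums are finite at each point. Outside a bounded ball about $x$, the function $\chi_x$ is a smooth function of boundedly many differences $\rho_y-\rho_x$ with $y$ near $x$, with uniformly bounded derivatives. So the columns of $\Sigma_1$ are atoms.

If $\zeta=D_1f$, then $\zeta_x=f-p_x$ on $xF_{i(x)}$, for some $p_x\in\PP_x$ with $p_1=\ell_1(f)$. The functions $f_n=\one_{\{|b|<n\}}f+\sum_{|x|=n}\chi_xp_x$ start at $\ell_1(f)$ and converge pointwise to $f$. Moreover,
\[f_{n+1}-f_n=\sum_{|x|=n}\one_{\{|b|=n\}}\chi_x(f-p_x)+\sum_{|x|=n,\ |y|=n+1}\chi_x\chi_y(p_y-p_x).\]
Summing over $n$ gives $\Sigma_1D_1f$.
\end{proof}

\subsection{Change of basepoint}
Put $\dot L=\ell^2(\G,Y)$ and $L=\ell^2\G\oplus\dot L$, with the left regular representation $\lambda$. A family of operators is \emph{uniformly band-dominated} if, for each $\eta>0$, all its members are $\eta$-close to operators of one fixed propagation.

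\begin{thm}\label{family}
There are operators $I_\tau(g,h)$ on $L$, for $\tau\in[0,1]$ and $g,h\in\G$, such that:
\begin{enumerate}[label=(\roman*),leftmargin=26pt]
\item $I_\tau(g,h)I_\tau(h,k)=I_\tau(g,k)$ and $\lambda(k)I_\tau(g,h)\lambda(k)^*=I_\tau(kg,kh)$;
\item the $I_\tau(g,h)$ are bounded uniformly in $\tau,g,h$, and norm continuous in $\tau$;
\item $P_\tau=I_\tau(1,1)$ is a band-dominated orthogonal projection, and $I_\tau(g,h)\equiv P_\tau$;
\item $I_0(g,h)=|\delta_g\ra\la\delta_h|\oplus\dot I(g,h)$ for some operators $\dot I(g,h)$ on $\dot L$;
\item the families $I_1(g,h)$ and $\dot I(g,h)$ are uniformly band-dominated.
\end{enumerate}
\end{thm}
\begin{proof}
For $0<\tau\leq1$, define row-finite matrices
\begin{align*}
\mathsf D_of&=\big(\tau^{1/2}\ell_o(e^{\tau\rho_o}f)\,\delta_o,\ \ e^{-\tau\rho_o}D_o(e^{\tau\rho_o}f)\big),\\
\mathsf S_o(\alpha,\zeta)&=e^{-\tau\rho_o}\big(\tau^{-1/2}\alpha(o)+\Sigma_o(e^{\tau\rho_o}\zeta)\big).
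\end{align*}
By Lemma \ref{synthesis}, $\mathsf S_o\mathsf D_o=1$. So the matrices $A_\tau(o',o)=\mathsf D_{o'}\mathsf S_o$ satisfy (i). We estimate their four blocks. For $z\in\G$, put
\[k=(o|o')_z,\qquad h=(\rho_{o'}-\rho_o)-(\rho_{o'}-\rho_o)(z).\]
By Lemma \ref{metric}(b), $|h|\leq Ce^{-\kappa k}$ on $B(z,R)$.

\emph{Step 1: the block on $\dot L$.} Let $\varphi$ be an atom at $x$, relative to $o$, and put $n=d(x,z)$. The corresponding entry at $z$ is
\begin{equation}\label{entry}
e^{-\tau(\rho(o,z)-\rho(o,x))}\,D_{o'}(e^{\tau h}\varphi)(z).
\end{equation}
It vanishes unless $(o|z)_x\leq K+R$, which we now assume. By Lemma \ref{metric}(a), the first factor is at most $Ce^{-\tau n}$. By Lemma \ref{metric}(b), the arguments $\rho_y-\rho_x$ of $G$ vary by at most $Ce^{-\kappa n}$ on $B(z,R)$. Since $D_{o'}$ kills constants, the second factor is at most $C(e^{-\kappa n}+\tau e^{-\kappa k})$.

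Suppose that $n$ and $k$ both exceed a suitable constant. We have $(x|o)_z\geq n-C$, so $(x|o')_z\geq\min\{n,k\}-C$. Let $i$ satisfy $w_i(z^{-1}o')\neq0$. Then $i\neq0$, and by \eqref{behind} the points $o$, $o'$ and all $y\in B(x,C)$ are behind $(z,i)$. Expand $e^{\tau h}G$ to order $m$ in the variables $\tau h$ and $\rho_y-\rho_x$, about their values at $z$. By (P), $D_{o'}$ kills the Taylor polynomial at $z$. So the second factor is at most $C(e^{-\kappa n}+\tau e^{-\kappa k})^{m+1}$. In all cases, \eqref{entry} is therefore bounded by
\begin{equation}\label{bound}
Ce^{-\tau n}\big(e^{-\kappa n}+\tau e^{-\kappa k}\big)\,e^{-\kappa m\min\{n,k\}}.
\end{equation}

Let $A^{(n)}$ be the part of this block with $d(x,z)=n$. Given $z$, there are boundedly many relevant $x$, since $x$ is close to $[o,z]$. Given $x$, there are at most $Ce^{\beta n}$ relevant $z$. Those with a given value of $k$ lie within $k+C$ of the point of $[o,o']$ at distance $d(o,x)+n-k+O(1)$ from $o$. So there are at most $Ce^{\beta k}$ of them. Since $\kappa m\geq\beta+1$, the Schur test gives
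\begin{equation}\label{shell}
\|A^{(n)}\|\leq C\big(e^{-\kappa n}+\tau e^{-\tau n}\big).
\end{equation}
The sum over $n$ is bounded uniformly in $\tau,o,o'$. This step is also valid at $\tau=0$, where the block is $D_{o'}\Sigma_o$.

\emph{Step 2: the other blocks.} The block from $\ell^2\G$ to $\dot L$ is a single column, at $o$. Its entry at $z$ is $\tau^{-1/2}e^{-\tau\rho(o,z)}D_{o'}(e^{\tau h})(z)$. As in Step 1, this is at most
\[C\tau^{1/2}e^{-\tau d(o,z)}e^{-\kappa mk}.\]
By the same counting, the part with $d(o,z)=n$ has squared norm at most $C\tau e^{-2\tau n}$.

The block from $\dot L$ to $\ell^2\G$ is a single row, at $o'$. Its entry at $x$ vanishes unless $(o|o')_x\leq K+R$. In that case it is at most $C\tau^{1/2}e^{-\tau d(x,o')}$, by Lemma \ref{metric}(a). Thus the column and the row have uniformly bounded norms.

The last block is $\ell_{o'}(e^{\tau(\rho_{o'}-\rho_o)})\,|\delta_{o'}\ra\la\delta_o|$, of norm at most $Ce^{-\tau d(o,o')}$. Hence the $A_\tau(o',o)$ are uniformly bounded. The same estimates show that the families $A_1(o',o)$ and $D_{o'}\Sigma_o$ are uniformly band-dominated.

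\emph{Step 3: continuity and compactness.} Fix $o,o'$. Then $k\geq d(o,z)-d(o,o')$, so \eqref{bound} improves \eqref{shell} to $\|A^{(n)}\|\leq C_{o,o'}e^{-\kappa n}$, uniformly in $\tau$. Each $A^{(n)}$ is norm continuous in $\tau\in[0,1]$. The row and the column are also norm continuous, and they are $O(\tau^{1/2})$. So $A_\tau(o',o)$ is band-dominated, and it extends continuously to
\[A_0(o',o)=|\delta_{o'}\ra\la\delta_o|\oplus D_{o'}\Sigma_o .\]
As $z\to\infty$, we have $w_i(z^{-1}o')-w_i(z^{-1}o)\to0$, and $h\to0$ on $B(z,R)$. Hence, for each $n$, the entries of $A^{(n)}(o',o)-A^{(n)}(o,o)$ tend to zero at infinity. Thus $A_\tau(o',o)\equiv A_\tau(o,o)$.

\emph{Step 4: normalization.} Let $P^o$ be the range projection of the idempotent $a_o=A_\tau(o,o)$. It lies in the C*-algebra generated by $a_o$, and it is continuous in $\tau$. We have
\[a_{o'}a_o\equiv a_{o'}A_\tau(o',o)=A_\tau(o',o)\equiv a_o,\]
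and symmetrically. So $P^o\equiv P^{o'}$. The operators $I_\tau(g,h)=A_\tau(g,h)P^h$ have all the required properties.
\end{proof}

\begin{proof}[Proof of Theorem D]
Let $\mathcal H$ be the space of functions $f$ on $\G$, modulo constants, with $D_1f\in\dot L$. By Lemma \ref{synthesis}, $D_1$ identifies $\mathcal H$ with the range of the bounded idempotent $D_1\Sigma_1$. So $\mathcal H$ is a Hilbert space, and $c(g)\colon f\mapsto f(g)-f(1)$ is a bounded functional on it. Left translation is uniformly bounded on $\mathcal H$, because $D_of=(D_o\Sigma_1)D_1f$. Moreover, $c$ is a cocycle for the dual representation.

Take $f=\rho_1-\rho_g$. The function $D_1f$ is bounded, uniformly in $g$. By \eqref{behind} and (P), it vanishes outside a fixed neighbourhood of $[1,g]$. So $\|f\|^2\leq C|g|$ for $g\neq1$, while $c(g)(f)\geq2|g|$. Hence $\|c(g)\|\geq|g|^{1/2}/C$.
\end{proof}

\section{The K-homology of the reduced group C*-algebra}
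\begin{thm}\label{alllocal}
Every class in $\K^*(\Cr)$ is represented by a local cycle.
\end{thm}
\begin{proof}
Represent the class $x$ by an essential unitary $U$ on $H=\ell^2(\G,H_1)$, with $U=U^*$ in the odd case. Write $\pi$ for the left regular representation on $H$. Let $\one_g$ denote the projection onto the $g$-th coordinate, in $H$ or in $L$.

\emph{Step 1: unitarization.} Put $\dot P=\dot I(1,1)$. By Theorem \ref{family}, the formulas
\[\sigma_\tau(g)=I_\tau(1,g)\lambda(g),\qquad\dot\sigma(g)=\dot I(1,g)\lambda(g)\]
define uniformly bounded representations on $P_\tau L$ and $\dot PL$. They satisfy $\sigma_\tau(g)\equiv P_\tau\lambda(g)\equiv\lambda(g)P_\tau$. On $H\otimes L$, put
\[J_\tau=\sum_g\one_g\otimes I_\tau(g,1),\qquad J'_\tau=\sum_g\one_g\otimes I_\tau(1,g).\]
These operators are uniformly bounded and $*$-strongly continuous in $\tau$. We have $J'_\tau J_\tau=1\otimes P_\tau$, and $J_\tau J'_\tau$ is an orthogonal projection commuting with $\pi\otimes\lambda$. Moreover, $J_\tau$ and $J'_\tau$ intertwine $\pi\otimes\sigma_\tau$ with the unitary representation $\pi\otimes\lambda$. Define $\dot J$ and $\dot J'$ in the same way from $\dot I$.

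\emph{Step 2: a Kasparov product.} The $P_\tau$ form a continuous path of projections in the C*-algebra of band-dominated operators commuting with $\lambda$ modulo compacts. Choose a continuous path of unitaries $W_\tau$ in this algebra, with $W_0=1$ and $W_\tau P_\tau W_\tau^*=P_0$. Put $G_\tau=\dot PW_\tau P_\tau$. Since $P_0-\dot P$ has rank one,
\[G_\tau^*G_\tau\equiv P_\tau,\qquad G_\tau G_\tau^*=\dot P,\qquad G_\tau\sigma_\tau(g)\equiv\dot\sigma(g)G_\tau .\]

Choose an approximate unit $0\leq u_n\leq1$ for $\Comp(H)$, quasicentral for $U$ and $\pi(\G)$, with $\|u_{n+1}-u_n\|\to0$. On $H\otimes L$, put
\[N=\sum_zu_{|z|}\otimes\one_z,\qquad s=N^{1/2},\qquad c=(1-N)^{1/2}.\]
The products $s\,(1\otimes\Comp(L))$ and $c\,(\Comp(H)\otimes1)$ consist of compact operators. Modulo compacts, $s$ and $c$ commute with $U\otimes1$, $\pi(g)\otimes1$, $1\otimes\lambda(g)$, and $1\otimes a$ for band-dominated $a$. Indeed, for $a$ of finite propagation, each of these commutators is a finite sum of weighted permutation matrices over $\G$ whose entries are compact and tend to zero.

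Let $T_\tau$ be the compression to $H\otimes(P_\tau L\oplus\dot PL)$ of
\[\begin{pmatrix}c\,(U\otimes1)&s\,(1\otimes G_\tau^*)\\ s\,(1\otimes G_\tau)&-c\,(U^*\otimes1)\end{pmatrix}.\]
By the preceding relations, $T_\tau$ is essentially unitary, and it commutes modulo compacts with $\pi\otimes(\sigma_\tau\oplus\dot\sigma)$. In the odd case it is an essential involution. All the compact errors are norm continuous in $\tau$. With $\mathbf J=J_\tau\oplus\dot J$ and $\mathbf J'=J'_\tau\oplus\dot J'$, put
\[Z_\tau=\mathbf JT_\tau\mathbf J'+1-\mathbf J\mathbf J' .\]
This family is a cycle on the Hilbert $C[0,1]$-module $C([0,1],H\otimes(L\oplus L))$, for the representation $\pi\otimes(\lambda\oplus\lambda)$ of $\Cr$. So $[Z_0]=[Z_1]$.

\emph{Step 3: the endpoints.} At $\tau=0$ we have $P_0L=\C\delta_1\oplus\dot PL$ and $G_0=\dot P$. Modulo compacts, $T_0$ is the direct sum of $U$, acting on $H\otimes\delta_1$, and of the compression of
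\[\begin{pmatrix}c\,(U\otimes1)&s\\ s&-c\,(U^*\otimes1)\end{pmatrix}\]
to two copies of $H\otimes\dot PL$. On the first summand, $J_0$ is an equivariant isometry. Replacing $N$ by $(1-t)N+t$ deforms the second summand to the flip, which gives a degenerate cycle. Hence $[Z_0]=x$.

At $\tau=1$, regard $H\otimes(L\oplus L)$ as an $\ell^2$-space over the copy of $\G$ coming from $L$. By Theorem \ref{family}(v), $\mathbf J$ and $\mathbf J'$ are band-dominated. So is $T_1$, and therefore so is $Z_1$. The diagonal unitary $\sum_z\pi(z)^{-1}\otimes\one_z$ conjugates $\pi\otimes\lambda$ to $1\otimes\lambda$, and it preserves propagation. Thus $Z_1$ is unitarily equivalent to a local cycle.
\end{proof}

Theorem C follows from Theorem \ref{alllocal} and Proposition \ref{localgamma}. Theorem \ref{gammapart} and Proposition \ref{summable} then complete the proof of Theorem \ref{main}.

\section{The lower bound}\label{sec:lower}
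We use Haagerup's inequality for hyperbolic groups \cite{dlH}:
\begin{equation}\label{RD}
\|\lambda(f)\|\leq C(1+n)\|f\|_2\quad\text{if $f$ is supported on the sphere of radius $n$.}
\end{equation}
The factor $1+n$ is too large for the final estimate, so we first prove a variant.

\subsection{A convolution inequality}
\begin{lem}\label{conv}
If $N\geq1$ and $\emptyset\neq X\subseteq B(1,N)$, then $\|\lambda(\one_X)\|\leq CN^{1/2}|X|^{1/2}\log^2(2|X|)$.
\end{lem}
\begin{proof}
Choose $K$ so that every triple of points has a centre at which all three Gromov products are at most $K$. Order $X$ uniformly at random. For $u\in\G$, let $w(u)$ be the first element of
\[X(u)=\{g\in X:(1|g)_u\leq K+\delta\},\]
if this set is non-empty. Let $D(z)$ be the number of values of $w$ on $\{u:(1|z)_u\leq K\}$. We claim that $\mathbb E\,D(z)\leq C\log(2|X|)$.

Put $X_k=\{g\in X:(g|z)_1\geq k\}$, and let $w_k$ be its first element, or a dummy symbol if it is empty. The expected number of $k$ with $w_k\neq w_{k+1}$ is the sum of $(|X_k|-|X_{k+1}|)/|X_k|$ over non-empty $X_k$. This is at most $1+\log|X|$. If $(1|z)_u\leq K$ and $|u|=k$, then $X_k\subseteq X(u)\subseteq X_{k-C}$. So $w(u)=w_k$ unless $w_{k-C}\neq w_k$. There are boundedly many such $u$ for each $k$, and the claim follows. Define $w'$ and $D'$ in the same way for $X^{-1}$, with an independent ordering.

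It suffices to bound the matrix $A(x,y)=\one_X(x^{-1}y)$. For each non-zero entry choose a centre $o$ of $1,x,y$, and give the entry the type $(w(x^{-1}o),w'(y^{-1}o))$. Let $A_{ww'}$ be the part of $A$ of type $(w,w')$, and let $X_{ww'}$ be the set of elements $x^{-1}y$ occurring in it. We claim that
\begin{equation}\label{block}
\|A_{ww'}\|^2\leq CN|X_{ww'}| .
\end{equation}
For an entry of this type, $o$ is close to $[x,xw]$ and to $[y,yw']$. Let $x'\in[x,1]$ be at distance $\lfloor(1|xw)_x\rfloor$ from $x$. It depends only on $x$ and $w$, and it is close both to $[x,xw]$ and to $[o,1]$. Define $y'$ similarly. If $|x'|\geq|y'|$, then $x'$ is close to $[o,y']$, hence to $[y,yw']$. So $y^{-1}x'$ is close to $[1,w']$, which leaves at most $CN$ choices of $y$ for a given $x$. Symmetrically, each column has at most $CN$ entries with $|x'|<|y'|$. Every row and column has at most $|X_{ww'}|$ entries. The Schur test, applied to the two parts, gives \eqref{block}.

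A row $x$ occurs with at most $D(x^{-1})$ values of $w$, and a column $y$ with at most $D'(y^{-1})$ values of $w'$. An element $g$ lies in at most $D(g)D'(g^{-1})$ of the sets $X_{ww'}$. For finitely supported unit vectors $\xi,\eta$, the Cauchy--Schwarz inequality gives
\[|\la A\eta,\xi\ra|^2\leq CN\sum_{g\in X}D(g)D'(g^{-1})\ \sum_xD(x^{-1})|\xi(x)|^2\ \sum_yD'(y^{-1})|\eta(y)|^2 .\]
By Markov's inequality, some pair of orderings makes each of the three sums at most four times its expectation.
\end{proof}

\begin{cor}\label{coeff}
Let $\pi_\pm$ be representations of $\Cr$ on $H_\pm$, and let $\xi\in H_+$, $\xi'\in H_-$. If $T\in\LL^p(H_+,H_-)$ with $p\geq1$, and $\eta>0$, then
\[\sum_{|g|\leq N}|\la\pi_-(g)T\pi_+(g)^{-1}\xi,\xi'\ra|^{p(1+\eta)}=O(N^{1+\eta}).\]
\end{cor}
\begin{proof}
Let $\phi$ be a matrix coefficient of $\pi_\pm$ with unit vectors, and put $X_t=\{g\in B(1,N):|\phi(g)|>t\}$. Then $t|X_t|\leq\|\lambda(\one_{X_t})\|$. By Lemma \ref{conv}, $|X_t|\leq C_r(N^{1/2}/t)^r$ for every $r>2$. Integrating over $t\leq1$ shows that $\phi$ has norm at most $C_\eta N^{1/2}$ in $\ell^{2+2\eta}(B(1,N))$.

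For $T$ of rank one, the function in the statement is a product of two coefficients. So the linear map sending $T$ to this function has norm $O(N)$ from $\LL^1$ to $\ell^{1+\eta}(B(1,N))$. It has norm $O(1)$ from the compact operators to $\ell^\infty$. The result follows by complex interpolation.
\end{proof}

\subsection{Combinatorial modulus}
Put $A(n,R)=\{g:||g|-n|\leq R\}$. Let $\Pi(n,R)$ be the set of edge paths in $A(n,R)$ whose endpoints have Gromov product at most $R$ at $1$. A function $\psi\geq0$ is \emph{admissible} for a family of paths if its sum over the vertex set of each path is at least $1$. Let $M_q(n,R)$ be the infimum of $\sum\psi^q$ over the functions admissible for $\Pi(n,R)$.

\begin{lem}\label{modulus}
If $\liminf_nM_q(n,R)=0$ for every $R$, then $\Cdim\leq q$.
\end{lem}
\begin{proof}
We use the following theorem of Carrasco Piaggio \cite{Car}, valid for compact, doubling, uniformly perfect spaces such as $(\bd\G,d_\e)$. Fix suitable constants $a,\Lambda>1$ and maximal $a^{-j}$-separated sets $Z_j$. A chain in $Z_j$ is a sequence whose consecutive balls of radius $\Lambda a^{-j}$ intersect. For $\xi\in Z_i$, consider the infimum of $\sum\psi^q$ over the functions on $Z_{i+k}$ which are admissible for the chains from $B(\xi,a^{-i})$ to the complement of $B(\xi,2a^{-i})$. Let $m_q(k)$ be the supremum of these numbers over $i$ and $\xi$. Then the conformal dimension is $\inf\{q:\liminf_km_q(k)=0\}$.

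Write $a=e^{\e l}$. Send $\xi'\in Z_j$ to the point $g_j(\xi')$ at distance $\lfloor lj\rfloor$ on a ray from $1$ to $\xi'$. This map is boundedly many-to-one, and it sends consecutive points of a chain to points at bounded distance. Stop a chain at its first exit from $B(\xi,2a^{-i})$, apply $g_{i+k}$, translate by $g_i(\xi)^{-1}$, and join consecutive points by geodesics. For large $k$, the result lies in $\Pi(n,R)$ whenever $|n-lk|\leq l$, with $R$ independent of $i,k,\xi$. Summing an admissible function over balls of bounded radius gives $m_q(k)\leq CM_q(n,R)$.
\end{proof}

Put $R'=R+3\delta+1$ and $D=\delta+3$.

\begin{lem}\label{subpath}
Let $n$ be large, let $g$ be a vertex of $\alpha\in\Pi(n,R)$, and let $x\in[1,g]$ have length $j$, with $R+\delta<j\leq n/2$. Then $\alpha$ has a subpath in $x\,\Pi(n-j,R')$ on which $j\leq(\cdot|g)_1\leq j+D$.
\end{lem}
\begin{proof}
Along $\alpha$, the function $(\cdot|g)_1$ moves in steps of at most $1$. It is at least $n-R$ at $g$, and at most $R+\delta$ at one endpoint. So there is a subpath on which it stays in $[j,j+D]$, with endpoints satisfying $(h|g)_1\leq j+1$ and $(h'|g)_1\geq j+D-1$. Then $(h|h')_1\leq j+1+\delta$. Every vertex $u$ of the subpath has $(u|x)_1\geq j-\delta$, so $0\leq d(x,u)-|u|+j\leq2\delta$. In particular, $(h|h')_x\leq3\delta+1$.
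\end{proof}

\subsection{Weights from an index}
Let $(\pi_\pm,F)$ be as in Theorem \ref{lower}. Taking adjoints if necessary, assume that its index is positive. Write $g.T=\pi_-(g)T\pi_+(g)^{-1}$, and put $c(s)=s.F-F\in\LL^p$ for $s\in S$.

\begin{prop}\label{weight}
For each $R$ there is a bounded function $\psi\geq0$ on $\G$ which is admissible for $\Pi(n,R)$ for all large $n$, and which satisfies $\sum_{|g|\leq N}\psi(g)^{p(1+\eta)}=O(N^{1+\eta})$ for every $\eta>0$.
\end{prop}
\begin{proof}
Fix a geodesic $[1,g]$ for each $g$. Let $\alpha\in\Pi(n,R')$, with $n$ large. Its steps have $d_\e$-length at most $Ce^{-\e n}$, and the $d_\e$-distance $t_0$ between its endpoints is bounded below. Choose $t$ uniformly in $[0,t_0]$, and take the first vertex at $d_\e$-distance at least $t$ from the initial one. This gives a probability measure $\nu$ on $\alpha$ with
\begin{equation}\label{frostman}
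\nu\{g:h\in[1,g]\}\leq C_0e^{-\e|h|}\qquad(h\in\G).
\end{equation}
Telescoping along the geodesics shows that $\sum_g\nu(g)\,g.F\in F+\mathcal C$, where $\mathcal C$ is the set of all sums
\[\sum_{h,s}\mu(h,s)\,h.c(s)\quad\text{with}\quad0\leq\mu(h,s)\leq C_0e^{-\e|h|},\qquad\sum_{|h|=k}\mu(h,s)\leq1\ \text{ for all }k,s .\]
The map $T\mapsto\sum_{|h|=k}\mu(h,s)\,h.T$ is contractive on the compact operators. On $\LL^2$, where $\G$ acts by a representation weakly contained in $\lambda$, it has norm at most $C(1+k)e^{-\e k/2}$ by \eqref{RD}. By interpolation, its norm on $\LL^{\max\{p,2\}}$ decays exponentially in $k$. So the sums converge uniformly, and $\mathcal C$ is a norm-compact set of compact operators.

Let $\mathcal V$ be the set of unit vectors in the kernels of the operators $F+T$, $T\in\mathcal C$. These kernels are non-zero, since the index is positive. The set $\mathcal V$ is relatively compact, because $v=(1-F^*F)v-F^*Tv$ on it. Put
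\[\Omega=\{x\in\G:\pi_+(x)\mathcal V\cap\mathcal V\neq\emptyset\}.\]
Take a finite $\frac14$-net in $\mathcal V$. At each $x\in\Omega$, one of the finitely many associated matrix coefficients has modulus at least $\frac12$. By \eqref{RD}, $\Omega$ has at most $C(1+j)^2$ elements of length $j$. Fix $j>R+\delta$ so large that this number is less than $e^{\e j}/C_0$.

Comparing kernels, we see that $F+T\neq x.(F+T')$ whenever $x\notin\Omega$ and $T,T'\in\mathcal C$. As $x$ ranges over the elements of length $j$ outside $\Omega$, the differences form a compact set which does not contain $0$. So there are finitely many vectors $\xi_i,\xi_i'$ such that $\sum_i|\la T''\xi_i,\xi_i'\ra|\geq1$ for each such difference $T''$. Put
\[\psi(g)=\sum_i\sum_{s\in S}|\la(g.c(s))\xi_i,\xi_i'\ra| .\]
The growth bound is Corollary \ref{coeff}.

Let $\alpha\in\Pi(n,R)$, with $n$ large. One average of the operators $g.F$ over $\alpha$ lies in $F+\mathcal C$. By \eqref{frostman} and the choice of $j$, there is a vertex $g$ of $\alpha$ such that the point $x\in[1,g]$ of length $j$ is not in $\Omega$. By Lemma \ref{subpath}, another average over $\alpha$ lies in $x.(F+\mathcal C)$. Hence the oscillations on $\alpha$ of the functions $g\mapsto\la(g.F)\xi_i,\xi_i'\ra$ add up to at least $1$. Since $(gs).F-g.F=g.c(s)$, this proves that $\psi$ is admissible.
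\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Fix $q>p$ and $R$. Let $\psi$ be given by Proposition \ref{weight} for $R'$. Put $a=(q-1)/2q>0$, and let $\eta>0$ be small enough that $p'=p(1+\eta)<q$.

For large $N$, there is $n\in[N/2,N]$ with $\sum_{A(n,R)}\psi^{p'}\leq CN^\eta$. The set $Z$ of points of $A(n,R)$ where $\psi>N^{-a}$ has at most $CN^{\eta+ap'}$ elements. The restriction $\psi_0$ of $\psi$ to $A(n,R)\setminus Z$ is admissible for the paths in $\Pi(n,R)$ which avoid $Z$, and
\[\sum\psi_0^q\leq CN^{\eta-a(q-p')} .\]

Let $g\in Z$. Let $\mathcal J$ be the set of multiples of $D+1$ in $(R+\delta,n/2]$, and let $x_j\in[1,g]$ have length $j$. The sets
\[X_j=\{h\in x_jA(n-j,R'):j\leq(h|g)_1\leq j+D\}\qquad(j\in\mathcal J)\]
are disjoint. Define $\psi_g(h)=\psi(x_j^{-1}h)/|\mathcal J|$ on $X_j$, and $\psi_g=0$ elsewhere. By Lemma \ref{subpath}, $\psi_g$ is admissible for the paths in $\Pi(n,R)$ through $g$. Since $\psi$ is bounded and $|\mathcal J|\geq N/C$, we have $\sum\psi_g^q\leq CN^{1+\eta-q}$.

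The maximum of $\psi_0$ and all the $\psi_g$ is admissible for $\Pi(n,R)$. Therefore
\[M_q(n,R)\leq CN^{\eta-a(q-p')}+CN^{2\eta+ap'+1-q}.\]
Both exponents are negative for small $\eta$. By Lemma \ref{modulus}, $\Cdim\leq q$. This holds for every $q>p$.
\end{proof}

The class $w$ of Lemma \ref{indexone} has index $1$. So Theorems \ref{main} and \ref{lower} together prove Theorem B.

\begin{thebibliography}{99}
\bibitem{Ada} S. Adams, \emph{Boundary amenability for word hyperbolic groups and an application to smooth dynamics of simple groups}, Topology 33 (1994).
\bibitem{BM} R. Basu, M. Mj, \emph{First passage percolation on hyperbolic groups}, arXiv:1909.03427.
\bibitem{BK} M. Bourdon, B. Kleiner, \emph{Some applications of $\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces}, Groups Geom. Dyn. 9 (2015).
\bibitem{CP} J.-M. Cabrera, M. Puschnigg, \emph{Finitely summable $\gamma$-elements for word-hyperbolic groups}, arXiv:2001.09979.
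\bibitem{Car} M. Carrasco Piaggio, \emph{On the conformal gauge of a compact metric space}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).
\bibitem{DGL} R. J. Deeley, M. Goffeng, L. Lorenzo, \emph{Finite-summability in the noncommutative geometry of crossed products}, arXiv:2611.19583.
\bibitem{Em} H. Emerson, \emph{Noncommutative Poincar\'e duality for boundary actions of hyperbolic groups}, J. Reine Angew. Math. 564 (2003).
\bibitem{EM} H. Emerson, R. Meyer, \emph{Dualizing the coarse assembly map}, J. Inst. Math. Jussieu 5 (2006).
\bibitem{EN} H. Emerson, B. Nica, \emph{K-homological finiteness and hyperbolic groups}, J. Reine Angew. Math. 745 (2018); arXiv:1312.4646.
\bibitem{GZ} C. Gartland, T. Zheng, \emph{Uniformly Lipschitz hyperbolic group actions on $\ell^p$}, arXiv:2609.30583.
\bibitem{Ger} D. M. Gerontogiannis, \emph{On finitely summable Fredholm modules from Smale spaces}, Trans. Amer. Math. Soc. 375 (2022).
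\bibitem{GM} M. Goffeng, B. Mesland, \emph{Spectral triples and finite summability on Cuntz--Krieger algebras}, Doc. Math. 20 (2015).
\bibitem{dlH} P. de la Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris 307 (1988).
\bibitem{Hei} J. Heinonen, \emph{Lectures on analysis on metric spaces}, Springer, 2001.
\bibitem{HR} N. Higson, J. Roe, \emph{Analytic K-homology}, Oxford University Press, 2000.
\bibitem{Ju} P. Julg, \emph{Remarks on the Baum--Connes conjecture and Kazhdan's property T}, Fields Inst. Commun. 13 (1997).
\bibitem{JV} P. Julg, A. Valette, \emph{K-theoretic amenability for $\mathrm{SL}_2(\mathbb Q_p)$, and the action on the associated tree}, J. Funct. Anal. 58 (1984).
\bibitem{KS} G. Kasparov, G. Skandalis, \emph{Groups acting properly on ``bolic'' spaces and the Novikov conjecture}, Ann. of Math. 158 (2003).
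\bibitem{Laf} V. Lafforgue, \emph{La conjecture de Baum--Connes \`a coefficients pour les groupes hyperboliques}, J. Noncommut. Geom. 6 (2012).
\bibitem{MS} D. Meintrup, T. Schick, \emph{A model for the universal space for proper actions of a hyperbolic group}, New York J. Math. 8 (2002).
\bibitem{Mey} R. Meyer, \emph{Equivariant Kasparov theory and generalized homomorphisms}, K-Theory 21 (2000).
\bibitem{MN} R. Meyer, R. Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006).
\bibitem{MY} I. Mineyev, G. Yu, \emph{The Baum--Connes conjecture for hyperbolic groups}, Invent. Math. 149 (2002).
\bibitem{Nis} S. Nishikawa, \emph{$\mathrm{Sp}(n,1)$ admits a proper $1$-cocycle for a uniformly bounded representation}, preprint, 2020.
\bibitem{Oz} N. Ozawa, \emph{Weak amenability of hyperbolic groups}, Groups Geom. Dyn. 2 (2008).
\bibitem{Pu} M. Puschnigg, \emph{Finitely summable Fredholm modules over higher rank groups and lattices}, J. K-Theory 8 (2011).
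\bibitem{PS} T. Pytlik, R. Szwarc, \emph{An analytic family of uniformly bounded representations of free groups}, Acta Math. 157 (1986).
\bibitem{RS} D. Rosenthal, D. Sch\"utz, \emph{On the algebraic K- and L-theory of word hyperbolic groups}, Math. Ann. 332 (2005).
\bibitem{Sk} G. Skandalis, \emph{Une notion de nucl\'earit\'e en K-th\'eorie (d'apr\`es J. Cuntz)}, K-Theory 1 (1988).
\bibitem{Th} K. Thomsen, \emph{The universal property of equivariant KK-theory}, J. Reine Angew. Math. 504 (1998).
\bibitem{Tu} J.-L. Tu, \emph{La conjecture de Baum--Connes pour les feuilletages moyennables}, K-Theory 17 (1999).
\end{thebibliography}
\end{document}
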